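\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\def\P{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{{\bf Exact asymptotics and the scaling function\\ for mean-field percolation of averages}}
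\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give the edges of the complete graph on $n$ vertices independent exponential weights of mean $n$, and let $L(n,\lambda)$ be the largest length of a path with average weight at most $\lambda$. Ding (2013) found that $L(n,\lambda)$ passes from order $(\log n)^3$ to a power of $n$ when $\lambda-1/\e$ is of order $(\log n)^{-2}$. A\"id\'ekon and Hu (2025) located this transition to first order, and determined $L(n,\lambda)$ below it and its exponent above it.

We determine $L(n,\lambda)$ up to a factor $1+o(1)$ below, at and above the transition. The transition takes place in a window of width $(\log n)^{-3}$ around the point where $\e\lambda=1+\pi^2/(2\log^2n)+\pi^2\log\log n/\log^3n$. In this window $L(n,\lambda)/(\log n)^4$ converges to an explicit deterministic function. We also prove Aldous's conjecture that $L(n,\lambda)/n$ has a limit for each fixed $\lambda>1/\e$. The limit is given by a cavity formula, and it is asymptotic to a constant times $\epsilon^{-3/2}\exp(-\pi/\sqrt{2\epsilon})$ as $\epsilon=\log(\e\lambda)\downarrow0$.
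\end{abstract}

\section{Introduction}

Let the edges of the complete graph on $n$ vertices carry independent exponential weights $X_e$ of mean $n$. Write $L(n,\lambda)$ for the largest number of edges in a self-avoiding path of average weight at most $\lambda$. Aldous \cite{Aldous98} proved that $L(n,\lambda)$ is $O(\log n)$ for $\lambda<1/\e$ and of order $n$ for $\lambda>1/\e$. He then asked \cite{Aldous03} for a scaling window in which the rescaled length converges to a deterministic function increasing from $0$ to $\infty$.

Ding \cite{Ding13} showed that the relevant scales are logarithmic. Put $\epsilon=\log(\e\lambda)$. For $\epsilon=\alpha(\log n)^{-2}$, he proved that the length has order $(\log n)^3$ when $\alpha$ is small and exceeds $n^{1/4}$ when $\alpha$ is large, so that a second transition lies in between. The sharpest results to date are those of A\"id\'ekon and Hu \cite{AH25}:
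\begin{equation}\label{eq-AH}
L(n,\lambda)=\frac{(1+o(1))(\log n)^3}{\pi^2/2-\alpha}\ \mbox{ if }\alpha<\tfrac{\pi^2}2\,,\qquad
L(n,\lambda)=n\,\e^{-(1+o(1))\pi/\sqrt{2\epsilon}}\ \mbox{ if }\alpha>\tfrac{\pi^2}2\,.
\end{equation}
The second estimate also allows $\alpha\to\infty$, provided that $\epsilon\to0$. These results leave open the behavior at the transition, and the order of magnitude of $L(n,\lambda)$ above it.

Our main theorem is a single asymptotic formula for all of these regimes. It involves one constant, which comes from the traveling wave problem
\begin{equation}\label{eq-wave}
g(y)=\e^{-1}\int_{-\infty}^{y+1}\big(1-\e^{-g(x)}\big)\,dx\quad(y\in\R)\,,\qquad \e^{-y}g(y)=\kappa_0|y|+o(1)\quad(y\to-\infty)\,.
\end{equation}
We show in Section~\ref{sec:solve} that exactly one pair $g\geq0$, $\kappa_0>0$ satisfies \eqref{eq-wave}. Set $\kappa=\e^{2/3}\kappa_0^2/(4\pi^2)$.

\begin{theorem}\label{thm-main}
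Let $\lambda=\lambda_n$ satisfy $0<\liminf\lambda_n\leq\limsup\lambda_n\leq1/\e$, and let $B>2$ be the unique solution of
\begin{equation}\label{eq-B}
\log(\e\lambda)=\frac{1}{B^2}\Big(\frac{\pi^2}{2}-\frac{\e^B}{\kappa n}\Big)\,.
\end{equation}
Then $L(n,\lambda)/(\kappa nB^3\e^{-B})\to1$ in probability.
\end{theorem}

In particular, a scaling function of the kind proposed by Aldous does exist, once the window is centered correctly.

\begin{cor}\label{cor-window}
Let $\lambda\to1/\e$, and define $x=x_n$ by
$$\e\lambda=1+\frac{\pi^2}{2(\log n)^2}+\frac{\pi^2(\log\log n+x)}{(\log n)^3}\,.$$
The following hold in probability.
\begin{enumerate}
\item[(i)] If $x$ is fixed, then $L(n,\lambda)/(\log n)^4\to\mathfrak m(x)$, where $\mathfrak m=\mathfrak m(x)>0$ solves
$$\log(\mathfrak m/\kappa)-\frac1{\pi^2\mathfrak m}=x\,.$$
\item[(ii)] If $x\to\infty$, then $L(n,\lambda)=(\kappa+o(1))\,n\,(\pi^2/2\epsilon)^{3/2}\,\e^{-\pi/\sqrt{2\epsilon}}$.
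\item[(iii)] If $\e\lambda=1+\pi^2/(2\log^2n)$, then $L(n,\lambda)=(1+o(1))(\log n)^4/(\pi^2\log\log n)$.
\end{enumerate}
\end{cor}

\noindent{\bf Remark.} Theorem~\ref{thm-main} contains both parts of \eqref{eq-AH}. It also gives $L(n,\lambda)=(1+o(1))|\epsilon|^{-1}\log n$ when $\epsilon(\log n)^2\to-\infty$, which sharpens \cite[Theorem 1.3]{Ding13}.
\smallskip

Our second theorem treats fixed $\lambda>1/\e$. Let $m,h>0$, let $(\xi_i)$ be a Poisson process of rate $1/\e$ on $(0,\infty)$, and let $Y_i$ be independent copies of a bounded variable $Y$, independent of $(\xi_i)$. Consider the equation
\begin{equation}\label{eq-RDE}
Y\stackrel{law}{=}\max(\mu_1,-\mu_2)\,,\quad\mbox{where $\mu_1\leq\mu_2$ are the two smallest of $h$ and $(\xi_i-m+Y_i)_{i\geq1}$.}
\end{equation}

\begin{theorem}\label{thm-fixed}
Equation \eqref{eq-RDE} has a unique solution in law. Let $Y,Y'$ be independent copies of it, and put $\nu_h(m)=\frac1{2\e}\E(m-Y-Y')^+$. For every $\lambda>1/\e$,
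$$\frac{L(n,\lambda)}n\to\delta(\lambda):=\inf_{h>0,\ m>\e\lambda}\ \frac1{m-\e\lambda}\int_0^m\nu_h(t)\,dt\quad\mbox{in probability.}$$
The function $\delta$ is continuous, and $\delta(\lambda)=(\kappa+o(1))(\pi^2/2\epsilon)^{3/2}\e^{-\pi/\sqrt{2\epsilon}}$ as $\lambda\downarrow1/\e$.
\end{theorem}

Together, the two theorems determine $L(n,\lambda_n)$ up to a factor $1+o(1)$ for every sequence $\lambda_n$ in a compact subset of $(0,\infty)$.

\smallskip
\noindent{\bf Related work.} Aldous \cite{Aldous05} conjectured the existence of $\delta(\lambda)$ and studied it non-rigorously, using a Lagrange multiplier and the cavity method. Equation \eqref{eq-RDE} is a scalar form of his recursion, with a cutoff $h$. His numerics suggested that $\delta$ vanishes like $\epsilon^3$. This was corrected by Ding and Goswami \cite{DG15}, who placed $L(n,\lambda)/n$ between $\e^{-C/\sqrt\epsilon}$ and $\e^{-c/\sqrt\epsilon}$ for small fixed $\epsilon$. For the traveling salesman problem the cavity predictions were proved by W\"astlund \cite{Wastlund10,Wastlund09}, from whom we borrow the idea of relaxing a degree constraint by a penalty.

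The cycle of minimum mean weight was studied by Mathieu and Wilson \cite{MW13} and by Ding, Sun and Wilson \cite{DSW}. The correction $\pi^2/(2\log^2n)$ appears in \cite{DSW}, and we use the random walk estimates proved there. Corrections of this type go back to Brunet and Derrida \cite{BD97}, whose particle system underlies the lower bounds in \cite{AH25}. The factor $B^3$ in Theorem~\ref{thm-main} parallels the second-order correction predicted in \cite{BDMM}. A similar transition of infinite order occurs for planted matchings; see \cite{SSZ} for a heuristic analysis by traveling fronts and \cite{DWXY} for rigorous bounds.

\smallskip
\noindent{\bf Main ideas of the proofs.} Long light paths compete for a few exceptionally light segments, and the constant $\kappa$ records the outcome of this competition. The cavity method describes the competition, but it is usually justified by local convergence, with $\lambda$ fixed. In the scaling window a long light path contains only about $\log n$ of these segments, each of length about $(\log n)^3$. We therefore carry out the cavity method at finite $n$.

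We replace the single path by a packing of disjoint paths and cycles, with a penalty for each endpoint. We then add a sparse Poisson family of half-edges, called stubs, at which paths may also end. A local change alters the optimal packing along one alternating trail, and hence affects at most one stub. This simple fact yields quantitative decorrelation of the cavity fields (Lemma~\ref{lem-pair}). It also shows that the stubs in use determine the empirical law of the fields, while being almost insensitive to the addition of a vertex. The perturbation is in the spirit of the pinning argument of Montanari \cite{Montanari08}.

It follows that the law of the fields nearly solves a delay equation (Proposition~\ref{prop-cavity}). We show that every near-solution is a sine arch, after exponential tilting, attached to the wave \eqref{eq-wave}. Here we use a Laplace transform identity of the kind introduced in \cite{BBD}, and a first integral, as in the solution of the matching equation (see \cite{PW18}). Finally we join the paths of the packing into one path by sprinkling, refining the constructions of \cite{Aldous98,DG15}. Shorter paths are found by the second moment method of \cite{Ding13}.

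\smallskip
\noindent{\bf Discussions and further questions.} Our results are laws of large numbers, and the fluctuations of $L(n,\lambda)$ remain open in every regime. We do not know a closed form for $\kappa$. It would also be natural to remove the cutoff $h$ from \eqref{eq-RDE}, and to apply the method to planted matchings.

\smallskip
\noindent{\bf A word on notation.} The positive constants $C,c$ may change between occurrences, and $x\asymp y$ means $cy\leq x\leq Cy$. We write $\|\cdot\|_k$ for the $L^k(\P)$ norm, and ``w.h.p.'' for ``with probability tending to $1$''. Parameters are fixed at the start of each section. We often use the Mecke formula \cite[Chapter 4]{LP17}: a Poisson process $\eta$ of intensity $\nu$ satisfies $\E\sum_{x\in\eta}\phi(x,\eta)=\int\E\phi(x,\eta\cup\{x\})\,\nu(dx)$, and likewise for tuples of distinct points.

\section{Optimal packings and their cavity fields}\label{sec:packing}

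In this section $m,h>0$, $H\geq h+m$ and $W\in(0,\infty]$ are arbitrary. The function $\rho$ is bounded away from $0$ and $\infty$ on $[-H,H]$ and vanishes elsewhere.

\subsection{The relaxed problem}

We work in a multigraph $\cG$ with a Poisson number of vertices of mean $n$. The weights $\xi_e$ of the edges joining two given vertices form a Poisson process of rate $1/(\e n)$ on $(0,\infty)$. The smallest of them has the law of $\e X_e$, so the threshold $\lambda$ becomes $\e\lambda$. We return to the original model in Section~\ref{sec:main-proof}.

The \emph{cost} of an edge is $\xi_e-m$. An edge is \emph{light} if $\xi_e\leq W$, and \emph{heavy} otherwise. Each vertex also carries \emph{stubs} $\sigma$, whose costs $z_\sigma$ form a Poisson process of intensity $\rho$. A \emph{packing} is a set of light edges and stubs in which every vertex has degree at most $2$. Its cost is the sum of the costs of its elements, plus $h$ for each vertex of degree $1$. Its \emph{gain} is minus its cost. Let $M$ be the a.s.\ unique optimal packing; it has no edge of cost above $2h$. Denote by $\Psi$ its gain, by $\ell(M)$ its number of edges, and by $N=N(M)$ its number of stubs.

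To \emph{mark} a vertex is to raise its degree by one, at no cost. Let $M^i$ be the optimal packing when $i$ is marked, and $M^{ij}$ the one when $i$ and $j$ are marked. Let $Y_i$ and $c_{ij}$ be the corresponding increases of the optimal cost; we call $Y_i$ the \emph{field} at $i$. Put
$$d_{ij}=Y_i+Y_j-c_{ij}\,,\qquad \hat F(y)=\tfrac1n\#\{i:Y_i\leq y\}\,,\qquad \cK F(y)=\e^{-1}\int_{-\infty}^{y+m}F(x)\,dx\,.$$
We abbreviate $\av{\phi_i}=n^{-1}\E\sum_i\phi_i$ and $\av{\phi_{ij}}=n^{-2}\E\sum_{i\ne j}\phi_{ij}$.

\begin{lemma}\label{lem-exchange}
Add a mark to a graph which may already have marks, so that no vertex has more than two. Then the optimal cost changes by an amount in $[-h,H]$, and the optimal packing gains or loses at most one stub.
\end{lemma}
\begin{proof}
Erasing a mark costs at most $h$. Adding a mark costs at most $h$ at a vertex of degree less than $2$. At a vertex of degree $2$ we first delete a stub or an edge, which costs at most $H$.

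Represent each penalty $h$ by a virtual stub, so that all degrees are $0$ or $2$. Let $M_1,M_2$ be the two optima. At each vertex, pair up the incident elements of $M_1\triangle M_2$, the new mark included, as follows. If the vertex has degree $0$ in one packing, pair the two elements of the other. Otherwise pair elements of $M_1$ with elements of $M_2$. Following the pairs from the new mark, we obtain a trail $T$ which ends at its only real or virtual stub. Now $M_1\triangle T$ is feasible for the second problem and $M_2\triangle T$ for the first, and the sum of the two costs is unchanged. By uniqueness $M_2=M_1\triangle T$.
\end{proof}

By the Mecke formula, $\av{\phi_i}$ is the mean of $\phi_v$ for a new vertex $v$ added to $\cG$. The vertex $v$ has the following \emph{options}: its light edges, where an edge of cost $w$ to $i$ has \emph{value} $w+Y_i$; its stubs, with values $z_\sigma$; and a virtual stub of value $h$. Here $Y_i$ is computed in $\cG$. Given $\cG$, the values of the real options form a Poisson process, and the mean number of them in $(-\infty,y]$ is
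\begin{equation}\label{eq-Ghat}
\hat G(y)=\cK\hat F(y)-\cK\hat F(y-W)+P(y)\,,\qquad P(y)=\mbox{$\int_{-\infty}^y$}\,\rho\,.
\end{equation}
Let $\mu_1\leq\mu_2$ be the two smallest values, with $\mu_2=\infty$ if there is no real option. Let $\Delta=\Psi(\cG+v)-\Psi(\cG)\geq0$. A marked vertex takes its best option, so
\begin{equation}\label{eq-recursion}
Y_v=\mu_1+\Delta\,.
\end{equation}
If $v$ has no parallel light edges, then $\Delta$ is the maximum of $(d-x-x')^+$ over pairs of options with values $x,x'$. Here $d=d_{ij}$ for two edges leading to $i$ and $j$, and $d=0$ for any other pair. Neglecting $d$ would give
$$\Delta^\circ=(-\mu_1-\mu_2)^+\,,\qquad Y^\circ=\mu_1+\Delta^\circ=\max(\mu_1,-\mu_2)\,.$$
If $\Delta=0$, adding $v$ leaves $M$ unchanged. In any case it changes the status of at most two stubs, by Lemma~\ref{lem-exchange}.

\subsection{Decorrelation through stubs}

A stub $\sigma$ of cost $z$ added at $j$ is used exactly when $Y_j<-z$, and then the new optimum is $M^j+\sigma$. Thus the stubs in use form a sample from which $\hat F$ can be estimated.

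\begin{lemma}\label{lem-variance}
For every bounded function $f$,
$$\E\Big(\sum_{\sigma\in M}f(z_\sigma)-n\int f(z)\rho(z)\hat F(-z)\,dz\Big)^2\leq2\,\E\sum_{\sigma\in M}f(z_\sigma)^2\,.$$
\end{lemma}
\begin{proof}
Let $M_{-\sigma}$ be the optimum after the deletion of $\sigma$. Expand the square and apply the Mecke formula to each term. The left side becomes
$$\E\sum_{\sigma\in M}f(z_\sigma)^2+\E\sum_{\sigma\ne\sigma'}f(z_\sigma)f(z_{\sigma'})\big(\1_{\sigma\in M}-\1_{\sigma\in M_{-\sigma'}}\big)\big(\1_{\sigma'\in M}-\1_{\sigma'\in M_{-\sigma}}\big)\,.$$
A term of the second sum vanishes unless $\sigma,\sigma'\in M$. By Lemma~\ref{lem-exchange}, each $\sigma$ has at most one partner $\sigma'$ with a nonzero term. We conclude with $2|xx'|\leq x^2+x'^2$.
\end{proof}

Let $\cZ_i$ consist of the stub in $M\triangle M^i$ and the stub in the component of $i$ in $M^i$, whenever these exist. Then $|\cZ_i|\leq2$. Define
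$$\Theta(x,y)=\Big\langle\1\{Y_i\leq y\}\sum_{\sigma\in\cZ_i}\frac{\1\{Y_i-z_\sigma\leq x\}}{\rho(z_\sigma)}\Big\rangle\,,\qquad\Theta=\Theta(m,\infty)\,.$$

\begin{lemma}\label{lem-pair}
Let $\rho_{\min}=\inf_{[-H,H]}\rho$.
\begin{enumerate}
\item[(a)] If $\phi\geq0$ is nonincreasing, then $\av{\phi(Y_i)(|d_{ij}|\wedge1)}\leq2\av{\phi(Y_i-1)}/(n\rho_{\min})$.
\item[(b)] $\av{\1\{Y_i\leq y,\ c_{ij}\leq x,\ d_{ij}\geq1\}}\leq\Theta(x,y)/n$.
\item[(c)] The expected number of edges on cycles of $M$ is at most $\Theta$.
\item[(d)] For every function $\chi$ with $|\chi|\leq1$,
$$\Big|\E\,\chi(\Psi)\Big(\ell(M)-\frac1{2\e}\sum_{\sigma\in M}\frac{\hat F(z_\sigma+m)}{\rho(z_\sigma)}\Big)\Big|\leq\Theta+H+n\av{(m-W-c_{ij})^+}\,.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i\neq j$, write $c=c_{ij}$ and $d=d_{ij}$, and add at $j$ a stub $\sigma$ of cost $-t$. It belongs to the new $M$ when $t>Y_j$, and to the new $M^i$ when $t>Y_j-d$. Both thresholds lie in $[-h,H]$. The field at $i$ becomes
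$$Y_i(t)=Y_i+(t-Y_j)^+-(t-Y_j+d)^+\,.$$
For $t$ in the interval $I$ between the thresholds we have $\sigma\in\cZ_i$ in the enlarged graph. For any $\psi\geq0$, the Mecke formula gives
\begin{equation}\label{eq-mecke}
n\Big\langle\int_{-H}^H\1\{\sigma\in\cZ_i\}\,\psi(Y_i(t),-t)\,dt\Big\rangle\leq\Big\langle\sum_{\sigma\in\cZ_i}\frac{\psi(Y_i,z_\sigma)}{\rho(z_\sigma)}\Big\rangle\,.
\end{equation}
If $d>0$, then $Y_i(t)=c-t\leq Y_i$ on $I$. If $d<0$, then $Y_i(t)=Y_i+r$ at $t=Y_j+r\in I$. Since $|I|=|d|$, parts (a) and (b) follow from \eqref{eq-mecke}.

Let $\tau$ be the length of $\{t\in I:Y_i(t)+t\leq m\}$, so that $n\av\tau\leq\Theta$. If $d<0$, then $Y_i(t)+t\leq c+r$ at $t=Y_j+r\in I$. Therefore
\begin{equation}\label{eq-tau}
\tau\geq d^-\wedge(m-c)^+\,.
\end{equation}
Above both thresholds $Y_i(t)=c-Y_j\geq-h$. So the set of such $t$ with $Y_i(t)+t\leq m$ is the possibly empty interval $I'=(Y_j+d^-,Y_j+m-c]\subseteq[-H,H]$.

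A new light edge of weight $\xi$ between $i$ and $j$ is used when $\xi<m-c$. It then lies on a cycle exactly when $M^{ij}$ connects $i$ to $j$. In that case $\sigma\in\cZ_i$ for all $t\in I\cup I'$. Since $(m-c)^+\leq\tau+|I'|$, part (c) follows from \eqref{eq-mecke}.

For (d), the Mecke formula for edges gives
\begin{equation}\label{eq-edges}
\E\,\chi(\Psi)\ell(M)=\frac n{2\e}\Big\langle\int_{(m-c-W)^+}^{(m-c)^+}\chi(\Psi+r)\,dr\Big\rangle\,.
\end{equation}
In the sum over stubs, expand $\hat F$ as a sum over $i$. The terms in which $\sigma$ sits at $i$ contribute at most $H$. By the Mecke formula for stubs, the other terms contribute
$$\frac n{2\e}\Big\langle\int_{Y_j}^H\chi(\Psi+t-Y_j)\1\{Y_i(t)+t\leq m\}\,dt\Big\rangle\,.$$
The part of this integral over $I$ is at most $\tau$ in absolute value. The part over $I'$ is the integral of $\chi(\Psi+r)$ over $d^-<r\leq m-c$. Comparing with \eqref{eq-edges} and using \eqref{eq-tau}, we obtain (d).
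\end{proof}

\section{Near-critical behavior of the optimal packing}\label{sec:critical}

In this section $A\to\infty$, and $\beta>0$ is any sufficiently small constant. We set
\begin{equation}\label{eq-param}
m=1+\frac{\pi^2}{2A^2}\,,\qquad K=n\e^{-A}\,,\qquad\mbox{and assume that }K\geq cA^{2/3}\,.
\end{equation}
With $q=A^\beta$, $p(y)=\e^{y-A/2}$ and $u(y)=1+\big||y|-A/2\big|$, we take
$$h=A/2+\log q+O(1)\,,\quad H=h+2\,,\quad W=20\log A+O(1)\,,\quad\rho\asymp q^{-10}p/u^2\ \mbox{ on }[-H,H]\,.$$
These conditions are preserved if $A$ is shifted by a constant while $n,h,W,\rho$ are kept. We write $x\preceq y$ if $x\leq(\log A)^Cy$ for large $A$. Exponents written $q^{O(1)}$ do not depend on $\beta$. Errors will be measured in the norm
$$\|f\|_*=\int_\R|f(y)|\,\frac{u(y)}{p(y)}\,dy\,.$$
For example, $P\leq Cq^{-10}p/u^2$ and $\|P\|_*\preceq q^{-10}$. The goal of the section is the following.

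\begin{prop}\label{prop-gain}
Let $\Psi^\circ$ be the largest gain of a packing with no stubs and no cycles. Then $\Psi^\circ/K\to\kappa_1:=\e^{-1/3}\kappa_0^2/4$ in $L^1$. The same holds with $W=\infty$.
\end{prop}

The function $\e^{\theta y}$ is fixed by $\cK$ when $\e^{m\theta-1}=\theta$. This equation has the root $\theta=a+\ii\omega$, where $a=\omega\cot m\omega$ and $\omega>0$ is the small solution of $\frac{m\omega}{\sin m\omega}\e^{1-m\omega\cot m\omega}=m$. Taylor expansion gives
\begin{equation}\label{eq-theta}
\pi/\omega=A+O(1/A)\,,\qquad a=1+O(A^{-2})\,,\qquad m\theta-1=\ii\omega\big(1+\ii\omega/3+O(\omega^2)\big)\,.
\end{equation}
In particular $\e^{ay}=(1+o(1))\e^y$ for $y=O(A)$. The function $S(r)=\e^{ar}\sin(\omega r)/\omega$ satisfies
\begin{equation}\label{eq-S}
S(r)=\e^{-1}\int_m^{r+m}S(t)\,dt\,.
\end{equation}

\subsection{A priori estimates}

We start by counting crossings of a strip, much as in \cite{DSW,AH25}. This lemma needs no lower bound on $K$.

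\begin{lemma}\label{lem-first}
Let $A$ be large, let $n$ and $W$ be arbitrary, and let $2h\geq A-10$. Then $\E\Psi^\circ\leq CK$. The largest gain of a packing without stubs has mean at most $C(K+1)$.
\end{lemma}
\begin{proof}
By monotonicity we may take $2h=b:=A-10$. A \emph{descent from} $x\in[0,b+m]$ is a sequence of costs whose partial sums, added to $x$, lie in $[0,b]$, except for the last one, which equals $-o<0$. Let $\nu_x$ be the measure which is $\e^{-k}$ times Lebesgue measure on descents with $k$ steps. The function $\psi(x)=S(b+m-x)$ is nonnegative on $[-m,b+m]$, and $\psi(x)=\e^{-1}\int_{x-m}^b\psi$ by \eqref{eq-S}. Iterating, we get $\int\psi(-o)\,d\nu_x\leq\psi(x)$. Hence the total mass $|\nu_x|$ is at most $C\e^{-A}$ for $x\geq b$. Since $(\log S)'\geq3/4$ on $[b+m,b+2m]$, we also get $\int(1+3o/4)\,d\nu_0\leq1$. Descents with one step show that $\int o\,d\nu_0\geq1/(2\e)$, so $|\nu_0|\leq0.9$.

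Consider a path of gain $g>0$, and a level $t\in(0,g)$. Take the first time at which its partial cost is below $-t-b$, and the last earlier time at which it is above $-t$. The subpath between these times is a descent from some $x\in(b,b+m]$, and $x-t$ depends only on the subpath. So $\Psi^\circ$ is at most the integral over $x\in(b,b+m]$ of the number of oriented paths in $\cG$ which are descents from $x$. This integral has mean at most $n\int_b^{b+m}|\nu_x|\,dx\leq CK$.

If a cycle has a subpath of cost more than $b$, deleting that subpath leaves a path of larger gain. Any other cycle of positive gain can be rooted so that its last partial sum is the smallest. Cutting at the successive minima splits it into $k$ descents from $0$, for some $k$, and its gain is at most $km$. So the total gain of all such cycles has mean at most $\sum_kkm|\nu_0|^k\leq C$.
\end{proof}

The next lemma is a maximum principle for $\cK$ on an interval of length slightly less than $A$.

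\begin{lemma}\label{lem-max}
Let $F$ be bounded, nondecreasing and zero on $(-\infty,-h)$, and let $\cE\geq0$. Suppose that $F\leq1+\cE$ on $\R$ and $F\leq\cK F+\cE$ on $(-\infty,h)$. Then $F\preceq(q+\|\cE\|_*)\,up$.
\end{lemma}
\begin{proof}
Let $D=\cK F-F$, which vanishes below $-h-m$. By \eqref{eq-S} and Fubini's theorem,
\begin{equation}\label{eq-identity}
\int_0^mS(r)F(y-r)\,dr=\int_{-h-m}^{y-m}S(y-x)D(x)\,dx\qquad(y\geq-h)\,.
\end{equation}
Put $y_1=A-h-4$ and $Q=q+\|\cE\|_*$. For $y\geq y_1-m$ we have $F(y)\leq1+\int_y^{y+1}\cE\leq CQp(y)$, as required. For $x\in[-h-m,y_1-m]$ we have $c\leq\sin(\omega(y_1-x))/\omega\preceq u(x)$. Since $|D|\leq D+2\cE$ there, \eqref{eq-identity} at $y_1$ gives
$$\int_{-h-m}^{y_1-m}S(y_1-x)|D(x)|\,dx\preceq Qp(y_1)\,.$$
For $x+m\leq y\leq y_1$, the inequality $\sin\omega(y-x)\leq\sin\omega(y_1-x)+\sin\omega(y_1-y)$ shows that $S(y-x)\preceq u(y)\e^{y-y_1}S(y_1-x)$. So the right side of \eqref{eq-identity} is $\preceq Qu(y)p(y)$. The left side is at least $cF(y-m)$.
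\end{proof}

\begin{lemma}\label{lem-moments}
The following hold uniformly over all $W\in(0,\infty]$, for each fixed $k$ and all $x\leq3$:
\begin{gather}
\E\hat F\preceq qup\,,\qquad\|N\|_k\preceq q^{-9}K\,,\label{eq-mean}\\
\|\hat F(y)\|_2+\|\hat G(y)\|_2\preceq qu(y)^2p(y)\,,\label{eq-L2}\\
\av{\1\{c_{ij}\leq x\}}\leq A^7\e^{x-A}\,.\label{eq-ctail}
\end{gather}
The bound on $\E\hat F$ remains true if $\rho$ is replaced by $r\rho$ with $0\leq r\leq1$, whether or not cycles are allowed in packings.
\end{lemma}
\begin{proof}
By \eqref{eq-recursion}, $\E\hat F(y)\leq\P(\mu_1\leq y)\leq\cK\E\hat F(y)+P(y)$ for $y<h$, so Lemma~\ref{lem-max} bounds $\E\hat F$. This uses only $Y_v\geq\mu_1$ and $Y_v\geq-h$, which also hold in the modified models.

Next let $F_k(y)=\av{N(M^i)^k\1\{Y_i\leq y\}}$ and $b_k=\E(N+1)^k$. In $\cG+v$, the packing $M^v$ is either $M$, or $M$ plus a stub, or $M^i$ plus an edge. Hence $F_k\leq b_k$, and $F_k\leq\cK F_k+b_kP$ below $h$. Lemma~\ref{lem-max} gives $F_k\preceq b_kqup$. By the Mecke formula,
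$$\E N(N-1)^k=n\int\rho(z)F_k(-z)\,dz\preceq b_k\,q^{-9}K\,,$$
and induction on $k$ bounds the moments of $N$.

By Lemma~\ref{lem-variance}, the variable $n\int\rho(z)\hat F(-z)dz$ has $L^2$ norm $\preceq q^{-9}K$. It is at least $n\hat F(y)\int_{-y-1}^{-y}\rho$. This bounds $\|\hat F(y)\|_2$ for $|y|\leq h$, and other $y$ are trivial. The bound on $\hat G$ follows from \eqref{eq-Ghat}.

Finally, $c_{ij}\leq x$ implies that $Y_i+Y_j\leq x+1$ or $d_{ij}\geq1$. The first case contributes at most $\sum_{|k|\leq H+1}\E\hat F(k+1)\hat F(x+1-k)\preceq q^2A^5\e^{x-A}$. For the second, note that
\begin{equation}\label{eq-mass}
\av{1/p(Y_i)}=\int\E\hat F/p\preceq qA^2\,.
\end{equation}
Thus $\Theta(x,\infty)\preceq q^{11}A^4\e^x$, and Lemma~\ref{lem-pair}(b) completes the proof.
\end{proof}

We next show that a new vertex is rarely used. Let $U(y)=\P(\mu_1\leq y,\ \Delta+\Delta^\circ>0)$, which vanishes for $y<-H$.

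\begin{lemma}\label{lem-used}
We have $U(\infty)\leq A^8\e^{-A}$ and $\|U\|_*\preceq q^2$. The set $\{y:u(y)>\log^2A\}$ contributes at most $1/A$ to $\|U\|_*$.
\end{lemma}
\begin{proof}
Write $r(y)=1+|y+A/2|$. Splitting according to $k=\lfloor\mu_1\rfloor$ and using \eqref{eq-L2}, we get
$$\P(\mu_1\leq y,\ \mu_1+\mu_2<1)\leq\sum_{-H-1\leq k\leq y\wedge0}\E\,\hat G(k+1)\big(\hat G(1-k)+p(1-k)\big)\preceq q^2\e^{-A}r(y)^5\,.$$
The term $p(1-k)$ accounts for the virtual stub. Parallel light edges at $v$ have probability at most $W^2/n$. In the remaining case, $v$ is used through edges to some $i\ne j$ with $d_{ij}\geq1$ and $c_{ij}\leq2m$. This has probability at most $W^2\av{\1\{c_{ij}\leq2m\}}$, so \eqref{eq-ctail} gives the bound on $U(\infty)$.

Consider this last case with $\mu_1\leq y<h$. Suppose first that one of the two edges attains $\mu_1$. By Lemma~\ref{lem-pair}(b) and \eqref{eq-mean}, this has probability at most
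$$\frac{W^2}n\Theta(2m,y+m)\preceq\frac{q^{10}}n\av{\1\{Y_i\leq y+m\}\,u(Y_i)^2/p(Y_i)}\preceq\frac{q^{11}}nr(y)^4\,.$$
Otherwise there is an option of value at most $y$ whose deletion leaves $\Delta>0$. By the Mecke formula, this has probability at most $\E[\hat G(y)\P(\Delta>0\mid\cG)]\leq\|\hat G(y)\|_2\,U(\infty)^{1/2}$. Altogether $U(y)\preceq q^2\e^{-A}r(y)^5+\e^{-A/3}p(y)$ for $y<h$. Integrate this bound, and use $U\leq U(\infty)$ above $h$.
\end{proof}

The bound $\Theta\preceq q^{11}A^4$ obtained above is too weak in the scaling window, where $M$ has about $A^4$ edges. We improve it by an anti-concentration argument.

\begin{lemma}\label{lem-Theta}
We have $\Theta\leq q^{O(1)}A^{7/2}$, and hence $\Theta=o(KA^3)$.
\end{lemma}
\begin{proof}
Define a measure $\pi_0$ on $\R$ by $\pi_0(f)=\langle p(Y_i)^{-1}\sum_{\sigma\in\cZ_i}f(Y_i-z_\sigma)\rangle$. By \eqref{eq-mass} its mass is $\preceq qA^2$. Evaluate it at a new vertex $v$. The event $\Delta>0$ contributes mass at most $2\int U/p\preceq q^2$. The event that the best option is a stub contributes at most $2\int\rho/p\leq1$. If $\Delta=0$ and the best option is virtual, then $\cZ_v$ is empty. If $\Delta=0$ and the best option is an edge of cost $w$ to $i$, then $Y_v=w+Y_i$ and $\cZ_v=\cZ_i$. Therefore
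$$\pi_0\leq\e^{m-1}\,\zeta*\pi_0+\pi_1\,,$$
where $\zeta$ is the law of a standard exponential variable minus $m$, and $\pi_1$ has mass $\preceq q^2$. Iterate this $k=\lceil A\rceil$ times. We have $\e^{k(m-1)}\leq C$, and $\zeta^{*k}$ has density at most $Ck^{-1/2}$. For $f(x)=\e^x\1\{x\leq m\}$ we obtain $\pi_0(f)\preceq qA^{3/2}+q^2A$. It remains to note that $\Theta\leq Cq^{10}A^2\pi_0(f)$.
\end{proof}

\subsection{The cavity equation}\label{sec:cavity}

Given $F$, write $G=\cK F$ and define
\begin{equation}\label{eq-T}
TF(y)=\begin{cases}0&y<-h\,,\\ G(y)\e^{-G(-y)}&-h\leq y<0\,,\\ 1-\e^{-G(y)}&0\leq y<h\,,\\ 1&y\geq h\,.\end{cases}
\end{equation}
For $y<0$, the probability $\P(Y^\circ\leq y\mid\cG)$ is given by this formula with $\hat G$ in place of $G$. For $y\geq0$ one must subtract $\P(\mu_2<-y\mid\cG)$.

Let $\cM$ be the $\sigma$-field generated by $\Psi$ and by the set of costs of the stubs in $M$.

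\begin{prop}\label{prop-cavity}
The random function $F=\E[\hat F\mid\cM]$ satisfies $\E\|F-TF\|_*\preceq q^{-8}$.
\end{prop}
\begin{proof}
Below $-h$ both functions vanish, and above $H$ we have $\E|F-1|\leq n^{-1/2}$. On $[-H,H]$, \eqref{eq-Ghat} and \eqref{eq-L2} give
\begin{equation}\label{eq-GK}
\|\hat G(y)-\cK\hat F(y)\|_2\leq Cq^{-10}p(y)/u(y)^2\,.
\end{equation}
For $k=1,2$, let $\cL_k=\{y\in[-H,H]:u(y)\leq k\log^2A\}$ and $[f]_k=\int_{\cL_k}|f|/p$. Each $\cL_k$ consists of a lower layer near $-A/2$ and an upper layer near $A/2$.

\smallskip
\emph{Between the layers.} Let $y\in[-H,H]\setminus\cL_1$. If $\Delta=0$, then adding $v$ does not change the data generating $\cM$, and $Y_v=\mu_1$. So for every function $\chi$ of these data with $|\chi|\leq1$, the Mecke formula gives
$$\E\,\chi\hat F(y)=\E\,\chi\,(1-\e^{-\hat G(y)})+O(U(y))\,.$$
Also $|TF(y)-G(y)|\leq G(y)G(|y|)$, where $G=\cK F$. Using \eqref{eq-L2} and \eqref{eq-GK}, we deduce that at $y$
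$$\E|F-TF|\preceq U+q^{-10}p/u^2+q^2u^4\e^{-u}p\,.$$
By Lemma~\ref{lem-used}, this region contributes $\preceq q^{-10}$. Since $u\preceq1$ on $\cL_1$, it remains to prove that $\E[F-TF]_1\preceq q^{-8}$.

\smallskip
\emph{A stable observation.} Divide $\cL_2$ into intervals $b$ of length $\asymp K^{-1/4}$. Let $N_b$ count the stubs of $M$ with $-z_\sigma\in b$. Take independent uniform variables $\zeta_b$ on $[0,1]$, put $O_b=\lfloor N_b/\sqrt K+\zeta_b\rfloor$, and let $\cO$ be generated by all the $O_b$ and $\zeta_b$. Let $n_b=n\int_b\rho(-y)dy$, and let $F'$ equal $\sqrt KO_b/n_b$ on $b$.

By Lemma~\ref{lem-variance}, the $L^2$ distance from $F'(y)$ to the $\rho(-\cdot)$-weighted mean of $\hat F$ over $b\ni y$ is at most $2\sqrt K/n_b\preceq q^{10}K^{-1/4}p(y)$. Since $\hat F$ is monotone, replacing it by these means changes it by at most $CK^{-1/4}\hat F(y+2)$ in $L^1[y,y+1]$. Hence $\|[\hat F-F']_2\|_2\leq A^{-1/8}$. The function $F'$ is measurable with respect to $\cO$, and so with respect to $\cM$ and the $\zeta_b$. By Jensen's inequality, the same bound holds with $F$ or $F_\cO:=\E[\hat F\mid\cO]$ in place of $\hat F$.

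Let $F_1,F_2$ be any two of $\hat F,F,F_\cO$. Using \eqref{eq-L2} outside $\cL_2$, we get $\|\cK F_1(y)-\cK F_2(y)\|_2\leq CA^{-1/8}p(y)$ on $\cL_1\cap[-h,h]$. Changing $G$ from $G_1$ to $G_2$ in \eqref{eq-T} changes the result at $y\in[-h,h]$ by at most
\begin{equation}\label{eq-Lip}
|G_1-G_2|(y)+\1\{y<0\}\,G_1(y)\,|G_1-G_2|(-y)\,.
\end{equation}
Since $p\leq Cq$ on $[-h,h]$, the Cauchy--Schwarz inequality gives $\E[TF_1-TF_2]_1\preceq q^2A^{-1/8}$. It therefore suffices to show that
\begin{equation}\label{eq-layer}
\E\big[F_\cO-\E[T\hat F\mid\cO]\big]_1\preceq q^{-8}\,.
\end{equation}

\emph{Inside the layers.} We prove \eqref{eq-layer} by three replacements. First, given $\cG+v$, the addition of $v$ changes $(O_b)$ with probability at most $2K^{-1/2}\1\{\Delta>0\}$. By the Mecke formula,
$$\E\big|F_\cO(y)-\P(Y_v\leq y\mid\cO)\big|\leq4K^{-1/2}U(y)\,,$$
where $\cO$ refers to $\cG$. This contributes $\preceq q^2K^{-1/2}$.

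Second, we replace $Y_v$ by $Y^\circ$. They differ with probability at most $U(\infty)$, which is negligible on the upper layer. On the lower layer the error is at most $\E\,\phi(\mu_1)(|\Delta-\Delta^\circ|\wedge1)$, where $\phi(y)=\1\{y\leq-A/2+\log^2A\}/p(y)$. Note that $\av{\phi(Y_i-m-1)}\preceq q$ by \eqref{eq-mean}. We distinguish four cases, according to the best option.
\begin{itemize}
\item It is a stub. This contributes at most $\int\phi\rho\preceq q^{-10}$.
\item It is an edge with a parallel light edge. This contributes $\preceq q/n$.
\item Its deletion leaves $\Delta>0$. This contributes at most $\|\int\phi\,d\hat G\|_2\,U(\infty)^{1/2}\leq\e^{-A/3}$.
\item It is an edge to $i$, and none of the above holds. Then $\Delta$ and $\Delta^\circ$ are both maxima over pairs containing this edge. So they differ by at most the largest $|d_{ij}|$ over the other light neighbors $j$ of $v$. By Lemma~\ref{lem-pair}(a), this contributes at most $W^2\av{\phi(Y_i-m)(|d_{ij}|\wedge1)}\leq q^{O(1)}/K$.
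\end{itemize}

Third, we replace $\P(Y^\circ\leq y\mid\cG)$ by $T\hat F(y)$. We have $\P(\mu_2<0)\leq U(\infty)$, and by \eqref{eq-GK} and \eqref{eq-Lip} the passage from $\hat G$ to $\cK\hat F$ costs $\preceq q^{-8}$. This proves \eqref{eq-layer}.
\end{proof}

\subsection{Solving the cavity equation}\label{sec:solve}

This subsection is deterministic. Let $\mathsf E$ be a standard exponential variable. The random walk with steps $1-\mathsf E$ oscillates, and it moves up by at most $1$ at a time. Optional stopping therefore gives, for $\phi$ bounded on $(-\infty,y_0+1]$,
\begin{equation}\label{eq-recurrence}
\phi(y)\leq\E\phi(y+1-\mathsf E)\mbox{ for all }y<y_0\quad\Longrightarrow\quad\sup_{y\leq y_0}\phi(y)\leq\sup_{[y_0,y_0+1]}\phi\,.
\end{equation}

This yields uniqueness in \eqref{eq-wave}. Given two solutions $g_1,g_2$, choose $t$ so that $g_1$ and $g_2(\cdot+t)$ have the same leading term at $-\infty$. Then $\phi(y)=\e^{-y}|g_1(y)-g_2(y+t)|$ is bounded, satisfies the hypothesis of \eqref{eq-recurrence} for every $y_0$, and tends to $0$ at $+\infty$. So $\phi=0$, and the normalization forces $t=0$. Existence is obtained in the next proof, whose hypotheses can be met by Proposition~\ref{prop-cavity}.

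\begin{lemma}\label{lem-profile}
Let $F$ be nondecreasing, zero on $(-\infty,-h)$ and constant on $[H,\infty)$. Suppose that $\|F-TF\|_*\leq q^{-2}$. Then, uniformly in such $F$ and in $|y|\leq H+2$,
$$F(y)=F_*(y)+o(A)\,p(y)\,,\qquad\mbox{where }F_*(y)=\kappa_0\e^{-1/6}\,\frac A\pi\cos\Big(\frac{\pi y}A\Big)\,p(y)\,.$$
\end{lemma}
\begin{proof}
It is enough to consider a sequence of such functions, and we pass to subsequences freely. Put
$$G=\cK F\,,\qquad\cE=F-TF\,,\qquad D=G-F\,,\qquad D_0=G-TF=D+\cE\,.$$
Note that $G'(y)=\e^{-1}F(y+m)$, that $F\leq\e G$, and that $F\leq2$.

\smallskip
\emph{Step 1: a representation of $G$.} Let $\Gamma=0$ on $(-\infty,m)$, $\Gamma(m)=\e^{-1}$, and $\Gamma'(r)=-\e^{-1}\Gamma(r-m)$ for $r>m$. Its transform is $\int\e^{zr}\Gamma(r)dr=\e^{mz-1}/(\e^{mz-1}-z)$. The only poles with $\Re z\leq2$ are $\theta$ and $\bar\theta$. Indeed, such a pole has $|z|\leq\e^{2m-1}<3$. For $m=1$, a non-real pole $x+\ii y$ would satisfy $\frac y{\sin y}\e^{1-y\cot y}=1$, which is impossible for $0<|y|<\pi$. This leaves the double pole at $1$, and Rouch\'e's theorem applies. Moving the inversion contour to $\Re z=2$, where the transform is $-\e^{mz-1}/z+O(|z|^{-2})$, we obtain for $r\geq0$
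$$\Gamma(r)=\Gamma_0(r)+O(\e^{-2r})\,,\qquad\Gamma_0(r)=\Re\frac{2\theta\e^{-\theta r}}{1-m\theta}=(2+o(1))\,\e^{-ar}\,\frac{\sin\omega(r-\frac23+o(1))}\omega\,.$$
Integration by parts gives
\begin{equation}\label{eq-rep}
G(y)=\int_y^\infty\Gamma(x-y)D(x)\,dx\,.
\end{equation}
We will use that $k(x,y):=1+|\sin\omega(x-y)|/\omega$ is at most $1+|x-y|$, and at most $C(u(x)+u(y))$.

\smallskip
\emph{Step 2: the upper front.} Define $s$ by $G(s)=1/10$. Since $G(h-\frac12)\geq\frac1{2\e}-o(1)$, we have $s<h-\frac12$. Lemma~\ref{lem-max} gives $G\preceq qup$, so $s\geq A/2-2\log q$. For any function $f$ write $\tilde f(y)=\e^{a(s-y)}f(y)$. Then
\begin{equation}\label{eq-error}
\int u\,|\tilde\cE|\leq C/q\,.
\end{equation}
On $[0,s]$ we have $G'\geq\e^{-1}F\geq G/3-|\cE|$, and hence $G(y)\leq\e^{(y-s)/3}$. Moreover $0\leq D_0\leq G^2$ on $[0,s]$, and $|D_0(x)|\leq C(1+x-s)$ for $x\geq s$. So \eqref{eq-rep} gives, for $0\leq y\leq s$,
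$$\tilde G(y)\leq C(1+s-y)\Big(1+\int_y^s\e^{(x-s)/3}\tilde G(x)\,dx\Big)\,.$$
By Gr\"onwall's inequality,
\begin{equation}\label{eq-top}
\tilde G(y)\leq C(1+s-y)\quad(0\leq y\leq s)\,,\qquad|\tilde D_0(x)|\leq C\e^{-|x-s|/2}\quad(x\geq0)\,.
\end{equation}

\emph{Step 3: the lower front.} On $(-\infty,0)$ we have $D_0\geq0$, and $D_0(x)\leq G(x)G(-x)$ if $x\geq-h$. Since $\tilde G\preceq q^2u$ there, \eqref{eq-top} shows that the integral of $u\tilde D_0$ over $[-s+6\log q,0]$ is $\preceq1/q$. The rest of the support of $D_0$ in $(-\infty,0)$ lies within $O(\log A)$ of $-A/2$. On it the phase $\e^{-\ii\omega x}$ is constant up to $o(1)$. Now $\int\e^{-\theta x}D(x)dx=0$, because $\e^{m\theta-1}=\theta$. With \eqref{eq-error} and \eqref{eq-top}, this gives $\int_{-\infty}^0\tilde D_0\leq C$. Consequently
\begin{equation}\label{eq-bottom}
\int u|\tilde D|\preceq1\,,\qquad\tilde F+\tilde G\preceq u\,,\qquad G(-h)\leq C\e^{-h-s}\,.
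\end{equation}
The second bound comes from \eqref{eq-rep}. The third holds because $D_0\geq cG$ on $[-h,-h+\frac12]$.

\smallskip
\emph{Step 4: the limiting wave.} Let $G_0(y)=\int_0^\infty\Gamma_0(x-y)D(x)dx$. It has the form $\Re(Z\e^{\theta y})$, so $\tilde G_0$ is a sinusoid of frequency $\omega$. By \eqref{eq-rep},
\begin{equation}\label{eq-linear}
|\tilde G-\tilde G_0|(y)\leq C\Big|\int_0^yk(x,y)|\tilde D(x)|\,dx\Big|+C\int_y^\infty\e^{(y-x)/2}|\tilde D(x)|\,dx\,.
\end{equation}
Along a subsequence, $h-s\to h_\infty\in[\frac12,\infty]$ and $G(s+\cdot)\to g$ locally uniformly. Here $g(y)=\e^{-1}\int_{-\infty}^{y+1}f$, where $f=1-\e^{-g}$ below $h_\infty$ and $f=1$ above. In particular $g>0$ everywhere. By \eqref{eq-error}, \eqref{eq-top} and \eqref{eq-linear}, there are numbers $\alpha_0$ and $\alpha_1=2\int\e^{-x}(g-f)(x)dx$ such that
$$\tilde G_0(s+y)\to\alpha_0-\alpha_1y\,,\qquad\e^{-y}g(y)=\alpha_0-\alpha_1y+o(1)\quad(y\to-\infty)\,.$$

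We claim that $(\alpha_0,\alpha_1)\ne(0,0)$. For $y\leq0$, the function $\psi(y)=\e^{-y}f(y)$ satisfies $\psi(y)\geq(1-\e^{y/3})\E\psi(y+1-\mathsf E)$. The function $\psi_1(y)=1+100\e^{y/3}$ satisfies the reverse inequality for $y\leq-11$. Applying \eqref{eq-recurrence} to $(c\psi_1-\psi)^+$ with small $c$, we get $\psi\geq c$ on $(-\infty,-11]$. This proves the claim.

Suppose that $h_\infty<\infty$, so that $s=A/2+\log q+O(1)$. For $|x|\leq s$ we have $\tilde D_0(x)\leq\tilde G(x)G(|x|)\preceq u(x)\e^{(|x|-s)/3}$. Hence the right side of \eqref{eq-linear} is $\preceq q^{-1/3}$ at the four points $A/2\pm1$ and $A/2\pm1-\pi/\omega$. But $\tilde G\geq0$, while $\tilde G_0$ changes sign under a shift by $\pi/\omega$. So $|\tilde G_0(A/2\pm1)|\preceq q^{-1/3}$. This forces $\tilde G_0(s+y)\to0$ for every $y$, contrary to the claim.

Thus $h-s\to\infty$. Then $f=1-\e^{-g}<g$ everywhere, and $\alpha_1>0$. The function $g(\cdot+\alpha_0/\alpha_1)$ solves \eqref{eq-wave} with $\kappa_0=\alpha_1\e^{\alpha_0/\alpha_1}$. Also, $G_0$ has a zero $y_*=s+\alpha_0/\alpha_1+o(1)$, and
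\begin{equation}\label{eq-G0}
G_0(y)=(\kappa_0+o(1))\,\e^{a(y-y_*)}\,\frac{\sin\omega(y_*-y)}\omega\,.
\end{equation}

\emph{Step 5: the position of the front.} Let $I(y)=\e^{-1}\int_y^{y+m}F(x)F(m-x)dx$. It vanishes for $y<-h-m$, and
$$I'(y)=F(-y)G'(y)-F(y)G'(-y)\,.$$
If we replace $F$ by $TF$ on the right, we obtain $G'(y)$ for $y<-h$, and the derivative of $G(y)(1-\e^{-G(-y)})$ for $-h<y<0$. The integrated error is at most $\int|\cE(y)|F(m-y)dy=o(\e^{-2s})$, by \eqref{eq-error} and \eqref{eq-bottom}. Therefore
$$I(0)=G(0)\big(1-\e^{-G(0)}\big)+G(-h)\e^{-G(h)}+o(\e^{-2s})=G(0)^2+o(\e^{-2s})\,.$$
By \eqref{eq-error}, \eqref{eq-top} and \eqref{eq-bottom}, $\int_{-A/4}^{A/4}|\tilde D|\leq C/(qA)$. So \eqref{eq-linear} shows that $|\tilde G-\tilde G_0|(0)$ and $\int_0^m|\tilde F-\tilde G_0|$ are at most $C/(qA)$. Since $\tilde F,\tilde G,\tilde G_0\preceq A$, we may replace both $F$ and $G$ by $G_0$ in the identity $I(0)=G(0)^2+o(\e^{-2s})$. A direct computation with $\e^{m\theta-1}=\theta$ then gives
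$$o(\e^{-2s})=\e^{-1}\int_0^mG_0(x)G_0(m-x)\,dx-G_0(0)^2=\tfrac12\Re\big(Z^2(m\theta-1)\big)\,.$$
By \eqref{eq-G0}, $Z^2$ has modulus $\asymp\e^{-2s}/\omega^2$ and argument $\pi-2\omega y_*$. In view of \eqref{eq-theta}, we conclude that $\sin(\pi-2\omega y_*+\omega/3)=o(\omega)$. Since $y_*=A/2+O(\log A)$, this means that
$$y_*=A/2+1/6+o(1)\,.$$

Finally, the right side of \eqref{eq-linear} is $o(A)$ uniformly for $|y|\leq H+5$. Indeed, if $u(y)\geq\sqrt A$ then $\int_0^y|\tilde D|=o(1)$, and otherwise we use \eqref{eq-bottom}. So $G=F_*+o(A)p$ on this interval, by \eqref{eq-G0}. As $F=\e G'(\cdot-m)$ is monotone, difference quotients give the same estimate for $F$.
\end{proof}

\subsection{The optimal gain}

\begin{proof}[Proof of Proposition~\ref{prop-gain}]
Let $F$ be as in Proposition~\ref{prop-cavity}, let $\cE=F-TF$, and put
$$\Sigma=\frac1{2\e}\sum_{\sigma\in M}\frac{F(z_\sigma+m)}{\rho(z_\sigma)}\,.$$
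We first show that $\Sigma/(KA^3)\to\kappa_1/\pi^2$ in $L^1$. For a deterministic $f$ with $|f|\leq CAp$, Lemma~\ref{lem-variance} and conditioning on $\cM$ give
$$\Big\|\sum_{\sigma\in M}\frac{f(z_\sigma)}{\rho(z_\sigma)}-n\int_{-H}^Hf(z)F(-z)\,dz\Big\|_2\leq Cq^{10}A^3\sqrt K=o(KA^3)\,.$$
Apply this to $f=F_*(\cdot+m)$ and to $f=Ap$, and use Lemma~\ref{lem-profile}. On the event $\{\|\cE\|_*\leq q^{-2}\}$, which holds w.h.p., we find that up to an error $o(KA^3)$ in $L^1$,
$$\Sigma=\frac n{2\e}\int_{-H}^HF_*(z+m)F_*(-z)\,dz=(1+o(1))\frac{\kappa_0^2\e^{-1/3}}{4\pi^2}KA^3\,.$$
Off this event, Lemma~\ref{lem-max} gives $\Sigma\preceq q^{10}A^3N(q+\|\cE\|_*)\preceq q^{13}A^3N\|\cE\|_*$. We have $\E N\|\cE\|_*\preceq q^{-16}K$. To see this, use Proposition~\ref{prop-cavity} when $N\leq q^{-8}K$. When $N>q^{-8}K$, use a high moment of $N$ and the bound $\E\|\cE\|_*^2\leq A^{10}$, which follows from \eqref{eq-L2}. So the complementary event contributes $o(KA^3)$, and the convergence of $\Sigma$ is proved.

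Regard $K$ as a function of $m$, so that $dK/dm=KA^3/\pi^2$. By Lemma~\ref{lem-pair}(d), Lemma~\ref{lem-Theta} and \eqref{eq-ctail},
$$\sup_{|\chi|\leq1}\Big|\E\,\chi(\Psi)\Big(\ell(M)-\kappa_1\frac{dK}{dm}\Big)\Big|=o(KA^3)\,.$$
Fix $J>0$, and let $m_J$ correspond to $A+J$. Keeping $n,h,W,\rho$ fixed, the last estimate holds uniformly on $[m_J,m]$, an interval of length $O(J/A^3)$. Moreover $d\Psi/dm=\ell(M)$. Taking $\chi(\Psi)=\operatorname{sign}(\Psi-\kappa_1K)$ and integrating, we obtain
\begin{equation}\label{eq-integrated}
\E|\Psi-\kappa_1K|\leq\E\Psi(m_J)+\kappa_1K\e^{-J}+o(K)\,.
\end{equation}

Next we remove the stubs. If their intensity is $r\rho$, then by Lemma~\ref{lem-moments}
\begin{equation}\label{eq-remove}
\frac d{dr}\E\Psi=n\int\rho(z)\av{(-z-Y_i)^+}dz\preceq q^{-9}K\,,
\end{equation}
whether or not cycles are allowed. With Lemma~\ref{lem-first}, this gives $\E\Psi(m_J)\leq CK\e^{-J}+o(K)$. Letting $J\to\infty$ in \eqref{eq-integrated}, we see that $\Psi/K\to\kappa_1$ in $L^1$.

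The cycles of $M$ form a packing. Its gain is at most $\Psi(m_J)$ plus $m-m_J$ times its number of edges. By Lemma~\ref{lem-pair}(c) and Lemma~\ref{lem-Theta}, this has mean at most $CK\e^{-J}+o(K)$ for every $J$. So forbidding cycles lowers $\E\Psi$ by $o(K)$. By \eqref{eq-remove}, then removing the stubs lowers it by a further $o(K)$. Hence $\Psi^\circ/K\to\kappa_1$ in $L^1$.

Finally, $\frac d{dW}\E\Psi=\frac n{2\e}\av{(m-W-c_{ij})^+}\leq CKA^7\e^{-W}$ by \eqref{eq-ctail}. So raising $W$ to $\infty$ increases $\E\Psi$ by $o(K)$. Since $\Psi^\circ\leq\Psi$ and $\Psi^\circ$ increases with $W$, the last assertion follows.
\end{proof}

\section{The second transition and its scaling window}

In this section we pass from packings to single paths and prove Theorem~\ref{thm-main}. Stubs play no further role in the arguments of this section.

\subsection{Paths confined to a strip}

Let $p_b^k(x,y)$ be the $k$-step transition density of the random walk with steps $\mathsf E-1$, killed on leaving $[0,b]$. We use the following estimates of Ding, Sun and Wilson \cite[Section 3]{DSW}. For large $b$ there is a number $\Lambda_b=\exp(-\pi^2/(2b^2)+O(b^{-3}))$ such that, for all $x,y\in[0,b]$,
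\begin{equation}\label{eq-DSW}
p_b^k(x,y)\leq Cb^2\Lambda_b^k\quad(k\geq1)\,,\qquad p_b^k(x,y)\geq cb^{-3}\Lambda_b^k\quad(k\geq b^2)\,.
\end{equation}

Fix $m_0>0$, $x_0\in[0,b]$, $x_1\in[1,b]$ and an integer $\ell\geq b^2$. Call an oriented path with $\ell$ edges \emph{confined} if the walk which starts at $x_0$ and has steps $\xi_e/m_0-1$ stays in $[0,b]$ and ends in $[x_1-1,x_1]$. Let $Z$ count the confined paths. Let $Q\geq1$ be an upper bound for $m_0^k\int p_b^k(x,y)dy$ over all $x$ and all $1\leq k\leq\ell$. Following \cite{Ding13}, we classify pairs of paths by the number of components of their intersection. A component may be a single vertex.

\begin{lemma}\label{lem-second}
We have $\E Z\geq cn\e^{x_1-x_0}(m_0\Lambda_b)^\ell b^{-3}$. The expected number of ordered pairs of confined paths whose intersection has $r\geq1$ components is at most
$$\E Z\cdot n\e^{x_1-x_0}\big((\ell+1)^3Q^2\e^b/n\big)^r\,.$$
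If $x_0=0$ and the two paths start at the same vertex, one factor $\e^b$ may be omitted. The expected number of disjoint pairs is $(\E Z)^2$.
\end{lemma}
\begin{proof}
By the Mecke formula, the step sequences of paths with $k$ edges from a given vertex have intensity $(m_0/\e)^k$ times Lebesgue measure. This is the law of the walk with steps $\mathsf E-1$, weighted by $m_0^k\e^t$, where $t$ is the total increment. Prescribing the last vertex as well costs a factor $1/n$. The first assertion now follows from \eqref{eq-DSW}, and the last is the Mecke formula again.

Given a confined path $\gamma$, there are at most $(\ell+1)^{3r}$ ways to choose the oriented common segments and their positions in a second path $\gamma'$. Each has increment at least $-b$. In the special case, the first has increment at least $0$. The rest of $\gamma'$ consists of at most $r+1$ segments, of which $r-1$ have both ends prescribed. Their total increment is at most $x_1-x_0+rb$. Integrating over these segments, from the last to the first, gives at most $n^{1-r}Q^{r+1}\e^{x_1-x_0+rb}$.
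\end{proof}

\subsection{Joining the paths}\label{sec:join}

In this subsection the parameters are those of Section~\ref{sec:critical}. A \emph{$b$-fan} at a vertex $x$ is a family of $\lceil\e^bb^{-4}\rceil$ paths from $x$ with distinct last vertices, called its \emph{leaves}. Each path must consist of $\lceil b^2\rceil$ light edges and have cost at most $b$. The paths may overlap.

\begin{lemma}\label{lem-fan}
Let $b\to\infty$ with $b\leq A/20$. W.h.p.\ the following holds. For every set $V_0$ of at most $n\e^{-A/3}$ vertices, at least $nb^{-11}$ vertices have a $b$-fan disjoint from $V_0$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem-second} with $m_0=Q=1$, $\ell=\lceil b^2\rceil$, $x_0=0$ and $x_1=b$. The walk has a step with $\mathsf E>W$ with probability at most $\ell\e^{-W}=o(b^{-3})$. So the number $Z'$ of confined paths made of light edges has mean at least $cn\e^bb^{-3}$. The bounds on pairs hold with $Z'$ in place of $Z$, by the same proof. By the inequalities of Chebyshev and Markov, w.h.p.\ $Z'\geq\E Z'/2$, and among these paths there are at most
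\begin{itemize}
\item $Z'b^7\e^{2b}$ intersecting pairs,
\item $Z'b^7\e^b$ pairs with the same first vertex,
\item $o(Z')$ pairs of distinct paths with the same first vertex and the same last vertex.
\end{itemize}
For the last item, note that such pairs have $r\geq2$ and that $n\geq\e^{20b}$.

By the Cauchy--Schwarz inequality, at most $(|V_0|(\ell+1)Z'b^7\e^{2b})^{1/2}=o(Z')$ of the paths meet $V_0$. Delete these, and delete the paths in the third item. There are at most $2n$ vertices w.h.p., so the first vertices with fewer than $\lceil\e^bb^{-4}\rceil$ remaining paths account for $o(Z')$ paths. By the Cauchy--Schwarz inequality again, the number of other first vertices is at least $cZ'/(b^7\e^b)\geq nb^{-11}$.
\end{proof}

Write $|\gamma|$ for the length of a path $\gamma$ and $\xi(\gamma)$ for its total weight. Define $\Pi(m)=\max_\gamma(m|\gamma|-\xi(\gamma))$, the maximum being over all paths in $\cG$.

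\begin{prop}\label{prop-path}
Assume \eqref{eq-param}. In probability, $\Pi(m)=A+(\kappa_1+o(1))K$, and the maximizing path has length $(\kappa_1/\pi^2+o(1))KA^3$.
\end{prop}
\begin{proof}
A single path is a packing when $W=\infty$, and $2h=A+o(K)$. So the upper bound on $\Pi(m)$ follows from Proposition~\ref{prop-gain}.

For the lower bound take $W=20\log A$, and let the packing which attains $\Psi^\circ$ consist of $k$ paths. Lowering $h$ by $\frac12\log q$ raises $\Psi^\circ$ by at least $k\log q$. Proposition~\ref{prop-gain} holds for both $\beta$ and $\beta/2$, so $1\leq k=o(K/\log A)$ w.h.p. Comparing in the same way with the value of $m$ that corresponds to $A-1$, we see that the packing has $O(KA^3)$ vertices.

Condition on the light edges, and orient each heavy edge by a fair coin. From each of the $2k$ endpoints in turn, we grow a structure in twelve stages, with
$$b_1=(\log\log A)^2\,,\qquad b_2=200\log A\,,\qquad b_3=\dots=b_{12}=A/20\,.$$
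At any moment, let $V_0$ consist of the vertices of the packing and of all fans chosen so far. Let $S_0$ contain just the endpoint. At stage $j$, reveal the heavy edges directed out of $S_{j-1}$ in order of increasing weight. Accept an edge if its head has a $b_j$-fan disjoint from $V_0$, and choose such a fan. Stop after $\lceil|S_{j-1}|b_j^{-11}\rceil$ acceptances, and let $S_j$ be the set of leaves of these fans.

Each structure has at most $A^C\e^{A/2}$ vertices, so $|V_0|\leq n\e^{-A/3}$ throughout. Also $|S_j|\geq|S_{j-1}|\e^{b_j}b_j^{-15}$, so $|S_{12}|\geq r:=\lceil A\e^{A/2}\rceil$. The edges out of $S_{j-1}$ have not been examined before stage $j$. By Lemma~\ref{lem-fan}, acceptances therefore occur at rate at least $|S_{j-1}|b_j^{-11}/(2\e)$. The last accepted edge thus has expected weight at most $W+2\e(1+b_j^{11}/|S_{j-1}|)=O(\log A)$. So the endpoint is joined within its structure to every vertex of $S_{12}$, at a cost of at most $A/2$ plus a variable of mean $O(\log A)$.

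Keep $r$ vertices of each $S_{12}$. For each of the $k$ paths, call one of its two sets the entry and the other the exit. Start from a uniformly chosen path. From the current exit, follow the lightest heavy edge directed into the entry of an unvisited path. Stop when at most $k/A$ paths are unvisited. When $j$ paths are unvisited, the chosen edge has expected weight $W+2\e n/(jr^2)\leq W+CK/(jA^2)$. So these edges have total expected weight $o(K)$. The paths are visited in uniformly random order and have positive gains, so the unvisited ones carry expected gain at most $\Psi^\circ/A$.

If $k'$ paths are visited, we have built a self-avoiding path whose cost is, in probability, at most
$$-\Psi^\circ-2hk'+(k'-1)A+o(K)\leq-A-\kappa_1K+o(K)\,.$$
This proves the first assertion. The maximizing path $\gamma$ satisfies $(m'-m)|\gamma|\leq\Pi(m')-\Pi(m)$ for all $m'$. To obtain its length, take $m'$ corresponding to $A\pm\eta$ and let $\eta\downarrow0$.
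\end{proof}

\subsection{Upper and lower bounds on the length}\label{sec:main-proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The right side of \eqref{eq-B} has derivative at most $-\pi^2/B^3$ on $[2,\infty)$. So $B$ is well defined for large $n$, and the assumptions on $\lambda$ give $B\to\infty$ and $B\leq\log n+O(\log\log n)$. With $\ell_*=\kappa nB^3\e^{-B}$, equation \eqref{eq-B} reads
\begin{equation}\label{eq-ell}
\epsilon=\frac{\pi^2}{2B^2}-\frac B{\ell_*}\,.
\end{equation}
After multiplying weights by $\e n'/n$, the original graph is w.h.p.\ sandwiched between the Poisson graphs with parameters $n'=n\pm n^{2/3}$. This changes $\epsilon$ by $O(n^{-1/3})$ and $B$ by $o(1)$. So it suffices to study the largest length $L$ of a path in $\cG$ with $\xi(\gamma)\leq\e\lambda|\gamma|$. Fix a small $\eta>0$. Passing to subsequences, we distinguish three cases.

\smallskip
\emph{Case 1: $\ell_*\geq B^{3.7}$.} Here $\e\lambda=1+\epsilon+O(B^{-4})$, and \eqref{eq-param} holds for $A=B+O(1)$. Note that $\kappa=\e\kappa_1/\pi^2$. For the upper bound take $A=B-1$. By Proposition~\ref{prop-path} and \eqref{eq-ell},
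$$L\leq\frac{\Pi(m)}{m-\e\lambda}=(1+o(1))\frac{B+\pi^2\ell_*/B^3}{\pi^2/B^3+B/\ell_*}=(1+o(1))\ell_*\,.$$
For the lower bound take $A=B-1+\eta$. The maximizing path has length $\ell=(\e^{-\eta}+o(1))\ell_*$, and its average weight is
$$m-\frac{\Pi(m)}\ell=1+\frac{\pi^2}{2B^2}-(\eta+o(1))\frac{\pi^2}{B^3}-(\e^\eta+o(1))\frac B{\ell_*}<\e\lambda\,.$$

In the other two cases $\ell_*<B^{3.7}$, and hence $B=\log n+O(\log\log n)$. We put $\ell=\lfloor(1-\eta)\ell_*\rfloor$.

\smallskip
\emph{Case 2: $(\log n)^{2.5}\leq\ell_*<B^{3.7}$.} Now $\e\lambda=1+\pi^2/(2\log^2n)-(1+o(1))\log n/\ell_*$, and the last term dominates $\log\log n/\log^3n$. Take $A=\log n+\log\log n$, so that $K\to0$. By Lemma~\ref{lem-first}, w.h.p.\ $\Pi(m)\leq A$. Therefore $L\leq A/(m-\e\lambda)=(1+o(1))\ell_*$.

For the lower bound, apply Lemma~\ref{lem-second} with
$$b=\log n-100\log\log n\,,\quad m_0=1/\Lambda_b\,,\quad Q=Cb^3\,,\quad x_0=b\,,\quad x_1=1\,.$$
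It gives $\operatorname{Var}Z/(\E Z)^2\leq C\ell^3b^9\e^b/n\to0$. So w.h.p.\ there is a confined path. Its average weight is at most $m_0(1-(b-1)/\ell)<\e\lambda$.

\smallskip
\emph{Case 3: $\ell_*<(\log n)^{2.5}$ and $\ell_*<B^{3.7}$.} Now $\epsilon=-(1+o(1))\log n/\ell_*$. The expected number of paths of length $k$ with average weight at most $\e\lambda$ is at most $n(\lambda k)^k/k!\leq n\e^{\epsilon k}$. The sum of this over $k\geq(1+\eta)\ell_*$ tends to $0$.

For the lower bound, apply Lemma~\ref{lem-second} with $m_0=\e\lambda<1$, $Q=1$ and $x_0=x_1=b=\ell^{1/3}$. Then $\E Z\geq n^{\eta-o(1)}$ and $\operatorname{Var}Z\leq n^{o(1)}\E Z$. So w.h.p.\ there is a confined path, and its average weight is at most $\e\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-window}]
Write $B=\log n-\log\log n-y$. For $y=O(\log\log n)$ we have $\ell_*=(1+o(1))\kappa\e^y(\log n)^4$, and \eqref{eq-ell} becomes
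$$x=y-(1+o(1))\frac{\e^{-y}}{\pi^2\kappa}+o(1)\,.$$
This gives (i), and also (iii), where $x=-\log\log n$. If $x\to\infty$ then $y\to\infty$, by monotonicity. So $B\e^B/n\to0$, and \eqref{eq-B} gives $B=\pi/\sqrt{2\epsilon}+o(1)$. This proves (ii).
\end{proof}

\section{The limit in the supercritical regime}

In this section we prove Theorem~\ref{thm-fixed}. We fix $h>0$, let $m$ range over a bounded interval, and fix $H\geq h+m$. We take $W=2H$ and $\rho=n^{-1/2}$ on $[-H,H]$. Heavy edges now cost more than $2h$, so excluding them does not change $\Psi$.

Let $T_*F$ be the distribution function of $Y^\circ$ when $\hat G$ is replaced by $G=\cK F$. Explicitly,
$$T_*F(y)=TF(y)-\1\{y\geq0\}\big(1-\e^{-G(-y)}(1+G(-y))\big)\,.$$
On nondecreasing functions which vanish below $-h$, this map is Lipschitz in $L^1[-H,H]$. Equation \eqref{eq-RDE} says that $F=T_*F$.

\begin{lemma}\label{lem-fixed}
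The equation $F=T_*F$ has a unique solution, and $\nu_h$ is continuous. With $\Phi_h(m)=\int_0^m\nu_h$, we have $\Psi/n\to\Phi_h(m)$ and $\ell(M)/n\to\nu_h(m)$ in probability.
\end{lemma}
\begin{proof}
A solution is the distribution function of a law on $[-h,h+m]$. It is positive on $[-h,\infty)$, because positivity propagates downward by $m$ at a time. Suppose that $F_1\ne F_2$ are solutions, and let $G_i=\cK F_i$. Let $t>0$ be minimal such that $F_1\leq F_2(\cdot+t)$ and $F_2\leq F_1(\cdot+t)$. Wherever $G_1(y)>0$,
$$G_2(y+t)-G_1(y)\geq\e^{-1}\int_{-h}^{-h+t}F_2>0\,,$$
and symmetrically. The $G_i$ are Lipschitz, so $G_1\leq G_2(\cdot+t')$ and $G_2\leq G_1(\cdot+t')$ for some $0\leq t'<t$. Realize the two processes of values as images of one unit-rate Poisson process under $G_1^{-1}$ and $G_2^{-1}$. Corresponding points differ by at most $t'$, and so do the two values of $\max(\mu_1,-\mu_2)$. This contradicts the minimality of $t$.

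We now repeat the argument of Section~\ref{sec:cavity}, with no need for weights. Divide $[-H,H]$ into intervals $b$ of length $\asymp n^{-1/8}$, and put $O_b=\lfloor n^{-1/4}N_b+\zeta_b\rfloor$. Here $\E N_b\leq n_b\asymp n^{3/8}$, so Lemma~\ref{lem-variance} shows that $\E\int_{-H}^H|\hat F-F_\cO|\to0$. Adding a vertex changes $(O_b)$ with probability at most $2n^{-1/4}$. By Lemma~\ref{lem-pair}(a), $\av{|d_{ij}|}=O(n^{-1/2})$, and hence $\E|Y_v-Y^\circ|=O(n^{-1/2})$. It follows that $\E\int_{-H}^H|F_\cO-T_*F_\cO|\to0$.

By Helly's selection theorem a solution exists. By uniqueness, $\hat F$ converges to it in probability, and it depends continuously on $m$. Now \eqref{eq-edges} with $\chi=1$ gives $\E\ell(M)/n\to\nu_h(m)$. Since $d\Psi/dm=\ell(M)$, and $\E\Psi=O(\sqrt n)$ at $m=0$, we get $\E\Psi/n\to\Phi_h(m)$. Adding a vertex changes $\Psi$ by at most $2H$, so the vertex exposure martingale gives $\operatorname{Var}\Psi=O(n)$. Finally, $\Psi$ is convex in $m$ and $\Phi_h$ is differentiable, so $\ell(M)/n$ converges as well.
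\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fixed}]
We work in $\cG$. This suffices, by the sandwich in Section~\ref{sec:main-proof} and the continuity of $\delta$ shown below.

For $m>\e\lambda$ we have $(m-\e\lambda)L\leq\Psi+2h$. So $L\leq(\delta(\lambda)+o(1))n$ w.h.p. Since $L$ has order $n$ by \cite{Aldous98}, it follows that $\delta>0$ on $(1/\e,\infty)$. The function $1/\delta(\lambda)=\sup_{h>0,m>1}(m-\e\lambda)/\Phi_h(m)$ is then finite and convex there, and hence continuous.

For the lower bound, fix $1/\e<\lambda'<\lambda$ and a large $h$. The function $R(m)=\Phi_h(m)/(m-\e\lambda')$ is at least $\delta(\lambda')$, and it tends to $\infty$ as $m\downarrow\e\lambda'$. The function $\nu_h$ is continuous, nondecreasing and at most $1$, and it has the same limit as $R$ at infinity. So there is an $m$ with
$$\delta(\lambda')-1/h\leq\nu:=\nu_h(m)\leq R(m)\,.$$
For this $m$, the packing $M$ has $o(n)$ stubs. It also has $o(n)$ cycles, because the expected number of light cycles of any fixed length is bounded. Delete the stubs, and one edge from each cycle. We are left with $k$ disjoint paths with $(\nu+o(1))n$ edges in total. Their total weight plus $2hk$ is $(m\nu-\Phi_h(m)+o(1))n\leq(\e\lambda'\nu+o(1))n$. In particular $k\leq Cn/h$.

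Choose $\eta>0$ with $\lambda'/(1-\eta)<\lambda$, and reserve each edge of $\cG$ with probability $\eta$. The other edges form a copy of $\cG$ with weights divided by $1-\eta$, and we find the above paths in that copy. Let $r=\lceil\sqrt h\rceil$, and discard the paths with fewer than $2r$ vertices. Use the first $r$ vertices of each remaining path as its entry and the last $r$ as its exit. Join the paths greedily by reserved edges, as in Section~\ref{sec:join}, until at most a fraction $1/h$ of them are unvisited.

The joining edges have expected total weight at most $Cn\log h/(\eta h)$. The expected loss of length is at most $Cn/\sqrt h$. For large $h$, the resulting path therefore has average weight below $\e\lambda$ and length close to $\nu n$, with probability close to $1$. Letting $h\to\infty$ and then $\lambda'\uparrow\lambda$, we obtain $L/n\to\delta(\lambda)$.

Finally, let $\lambda_n\downarrow1/\e$ slowly enough, along any given sequence of values, that $L(n,\lambda_n)/(n\delta(\lambda_n))\to1$ in probability. Corollary~\ref{cor-window}(ii) then gives the asymptotics of $\delta$.
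\end{proof}

\end{document}
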